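# Equilibrium and complete convergence for the Bolker–Pacala model in the continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatial logistic (Bolker–Pacala–Dieckmann–Law) process in $\mathbb R^d$, $d\ge1$, at large but fixed carrying capacity. For general even dispersal and competition kernels with exponential tails, we prove survival and the existence of a nontrivial stationary state. If the constant solution of the kinetic equation is stable, we prove that this state is unique, that it mixes exponentially in time and space, and that the law of the process converges from every initial configuration of subexponential growth. The stability condition holds for every positive definite competition kernel, for equal kernels, and for all kernels when the net growth rate is small.

## 1. Introduction

Kondratiev and Kozitsky [1] showed that competition keeps the local moments of an infinite population of immigrants bounded. The underlying question is whether local competition drives a population in $\mathbb R^d$ to an equilibrium. For homogeneous immigration, the stationary regime was constructed in [2]. We answer the question at high density for the main model of this theory [3], in which new individuals are offspring of existing ones. Its generator is

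$$\mathcal LF(\gamma)=\int (a^+*\gamma)(y)\,[F(\gamma\cup y)-F(\gamma)]\,dy+\sum_{x\in\gamma}\kappa(x,\gamma)\,[F(\gamma\setminus x)-F(\gamma)],$$

$$\kappa(x,\gamma)=m+\frac1K\sum_{y\in\gamma\setminus x}a^-(x-y).$$

We identify a configuration $\gamma\subset\mathbb R^d$ with its counting measure, and $|x|$ denotes the maximum norm.

**Standing assumptions.** We have $0<m<1$, $\rho=1-m$ and $K\ge1$. The kernels $a^\pm$ are even probability densities, continuous almost everywhere. They are at least $a_0>0$ near the origin and at most $Ce^{-2\alpha|x|}$ for some $\alpha\in(0,1]$.

The state space is

$$\mathcal X=\Big\{\gamma:\ \sum_{x\in\gamma}e^{-\theta|x|}<\infty\text{ for all }\theta>0\Big\}.$$

It carries every law of bounded intensity, including the sub-Poissonian states of [1]. Section 2 constructs the process $(\eta_t)$ and its semigroup $P_t$ on $\mathcal X$ as a limit of finite systems. A *local* function is a bounded measurable function of the configuration in a bounded set.

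### Results

**Theorem 1.** For all large $K$, the process survives with positive probability from every nonempty $\gamma\in\mathcal X$. It has a translation-invariant stationary law $\nu$ with $\nu(\{\emptyset\})=0$.

The kinetic equation of the model is

$$\partial_tu=a^+*u-mu-u\,(a^-*u).\tag{1.1}$$

Put $J=a^+-\rho a^-$. We say that **(S)** holds if the constant solution $\rho$ is stable in both of the following senses.

* **(S1)** The Fourier transform satisfies $\hat J(k)<1$ for all $k$.
* **(S2)** For all $0<c<C$, we have $\|u_t-\rho\|_\infty\to0$ uniformly over data with $c\le u_0\le C$.

**Proposition 2.** Condition (S) holds in each of these cases:

* (a) $\hat a^-\ge0$, with $a^+$ and $m$ arbitrary;
* (b) $a^+\ge\rho a^-$, in particular if $a^+=a^-$;
* (c) $a^\pm$ are arbitrary and $m$ is close enough to $1$.

Case (a) includes Gaussian and exponential competition kernels of any range.

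**Theorem 3.** Assume (S). For all large $K$ the following hold.

1. **Complete convergence.** For every $\gamma\in\mathcal X$ there is $\Theta(\gamma)\in[0,1]$ such that, for every local $F$,
$$P_tF(\gamma)\longrightarrow(1-\Theta(\gamma))F(\emptyset)+\Theta(\gamma)\,\nu(F).$$
In particular, every stationary law on $\mathcal X$ is a mixture of $\delta_\emptyset$ and $\nu$.
2. **The weight.** For finite $\gamma$, $\Theta(\gamma)$ is the survival probability. We have $\Theta(\gamma)=1$ for every infinite $\gamma$ with a bounded number of points per unit cube, and for almost every nonempty $\gamma$ under any translation-invariant law on $\mathcal X$.
3. **Mixing.** For local $F,G$, with $G_z$ the translate of $G$ by $z$,
$$\|P_tF-\nu(F)\|_{L^2(\nu)}\le C_{F,K}\,e^{-ct},\qquad|\mathrm{Cov}_\nu(F,G_z)|\le C_{F,G,K}\,e^{-c_K|z|}.$$
The rate $c>0$ does not depend on $K$.
4. **Density.** The intensity of $\nu$ is $K(\rho+o(1))$ as $K\to\infty$.

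Condition (S) can fail, since (1.1) has periodic steady states for some kernels [4]. We make no uniqueness claim in that case, and we do not treat small $K$.

### Previous results

In the continuum, the evolution of sub-Poissonian states was constructed in [5, 6]. Fournier and Méléard [7] found a nontrivial equilibrium in the detailed balance case $m=0$, $a^+=a^-$, where it is Poisson. The existence of a limiting distribution is called "the central mathematical topic" concerning the model in [8].

The strongest long-time results concern lattice versions.

* Etheridge [9] proved survival for a system of interacting diffusions. Hutzenthaler and Wakolbinger [10] proved convergence for on-site competition, using monotonicity and duality.
* Birkner and Depperschmidt [11] proved complete convergence at high density in discrete time. Their kernels have finite range, and their competition is a small perturbation of on-site competition. Complete convergence for a discrete-time branching annihilating walk is proved in [12].
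* Maillard and Penington [13] proved survival and a shape theorem at high density, in continuous time and with non-local competition. Their theorems do not concern equilibria.

To my knowledge, Theorems 1 and 3 give the first nontrivial equilibrium of the continuum model outside detailed balance, and its first complete convergence theorem in the survival regime.

### Method

The process is not monotone, and its rates are unbounded. The main step is to show that an arbitrary change inside one cube is forgotten **in total variation** after time $O(\log K)$. First, linear stability reduces the $O(K)$ discrepancies between two coupled copies to a power of $\log K$. A change of measure then hides the remaining ones in the demographic noise.

Finite speed of propagation turns this into a contraction of Dobrushin–Shlosman type [14]. Empty and overcrowded regions are absorbed into a weight built from oriented percolation. Combining contraction with a change of measure is familiar from stochastic PDE [15], and the comparison with percolation goes back to [16].

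**Notation.** *Sites* are points of $\mathbb Z^d$. We put $Q_z=z+[0,1)^d$, $B_R(z)=\{x:|x-z|\le R\}$ and $B_R=B_R(0)$. For laws, $\|\mu-\mu'\|=\sup_E|\mu(E)-\mu'(E)|$. Constants $c,C$ may depend on $d,m,a^\pm$ and on auxiliary parameters already fixed. They do not depend on $K$ unless indicated.

## 2. Construction and speed of propagation

We drive all processes by the same Poisson marks, as in [17]. A birth mark $(t,y,u)$ creates a particle at $y$ if its height $u$ is at most $a^+*\eta_{t-}(y)$. Each initial particle and each birth mark carries its own Poisson process of death marks $(t,u)$. A particle at $x$ dies at the first such mark with $u\le\kappa(x,\eta_{t-})$. For finite initial configurations, the population is dominated by a Yule process.

For $0<\theta\le\alpha$ put

$$Y^\theta_\gamma(x)=K^{-1}\sum_{y\in\gamma}e^{-\theta|x-y|},\qquad Y_\gamma=Y_\gamma^\alpha.$$

With $\psi=e^{-\theta|\cdot-x|}$ we have

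$$\frac1K\int\psi\,(a^+*\gamma)\le CY^\theta_\gamma(x),\qquad\frac1K\sum_{y\in\gamma}\psi(y)\kappa(y,\gamma)\ge c_\theta Y^\theta_\gamma(x)^2-CY^\theta_\gamma(x).\tag{2.1}$$

The second bound is the cell argument of [1]. Partition space into cubes so small that $a^-(y-y')\ge a_0$ within each. If cube $j$ holds $N_j$ points, the sum is at least $cK^{-1}\sum_j\psi_jN_j(N_j-1)$, and Cauchy–Schwarz applies.

Thus $\mathcal LY^\theta\le CY^\theta-c_\theta(Y^\theta)^2$. Gronwall's inequality, Jensen's inequality and comparison with the logistic equation give

$$\mathbb EY^\theta_{\eta_t}(x)\le e^{Ct}Y^\theta_\gamma(x),\qquad\mathbb EY^\theta_{\eta_t}(x)+\int_t^{t+1}\mathbb E\big[Y^\theta_{\eta_s}(x)^2\big]ds\le C_\theta\quad(t\ge1).\tag{2.2}$$

The first bound holds for all $t\ge0$. The second is uniform in the initial configuration.

**Lemma 4.** Let $\gamma,\gamma'$ be finite and differ only in $Q_z$. Let $R\ge1$ be an integer, $T\ge1$, and $y=1+\sup_{B_R(z)}Y_{\gamma\cup\gamma'}$. The probability that the two processes differ outside $B_R(z)$ at some time $t\le T$ is at most

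$$CKR^dy^Ce^{CT}\exp\big(-cR\min\{1,K/T\}\big).$$

*Proof.* Fix $x\in B_R(z)$ and write $Y_t=Y_{\eta_t}(x)$. By (2.1), $\mathcal Le^{KY}\le Ke^{KY}(C_1-c_1Y^2)$. Put $y(t)=y/(1+c_1yt)$ and $C_2=(C_1/c_1)^{1/2}$. The drift of $e^{K(Y_t-y(t))}$ is nonpositive when $Y_t\ge y(t)+C_2$. Otherwise it is at most $Ke^{KC_2}(C_1+c_1y(t)^2)$. Optional stopping gives

$$\mathbb P\big(Y_t\ge y(t)+C_2+s\text{ for some }t\le T\big)\le CK(T+y)e^{-Ks}.\tag{2.3}$$

Let $Z_t=\sum_{x\in\eta_t\triangle\eta'_t}e^{\alpha|x-z|}$. A discrepancy at $x$ creates new ones by birth with intensity at most $a^+(\cdot-x)$. It creates one by the death of a common particle $x'$ at rate at most $K^{-1}a^-(x'-x)$. So the drift of $Z$ is at most

$$C\sum_{x\in\eta_t\triangle\eta_t'}e^{\alpha|x-z|}(1+Y_{\eta_t}(x)).$$

Stop when a discrepancy appears outside $B_R(z)$, or when the event in (2.3) occurs at a site of $B_R(z)$. Until then the drift is at most $C_3(1+y(t)+s)Z_t$. Also $Z_0\le CKy$. The probability in question is therefore at most

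$$CKR^d(T+y)e^{-Ks}+CKy(1+c_1yT)^Ce^{C_3(1+s)T-\alpha R}.$$

Take $s=\alpha R/(2C_3T)$. ∎

Suppose $\gamma,\gamma'$ agree on all $Q_z$ with $|z|\le r$, where $r\ge4$. Put $y_z=1+\sup_{|x|\le2|z|}Y_{\gamma\cup\gamma'}(x)$. Changing one cube at a time gives

$$\mathbb P\big(\text{the processes differ in }B_{r/4}\text{ by time }T\big)\le CK\sum_{|z|>r}|z|^dy_z^Ce^{CT-c|z|/T}.\tag{2.4}$$

For $\gamma\in\mathcal X$ we have $Y_\gamma(x)\le e^{o(|x|)}$. By Borel–Cantelli, the processes started from $\gamma\cap[-n,n)^d$ are eventually independent of $n$ on every bounded space-time set. This defines $\eta_t$.

Call an event *locally witnessed* if it is an increasing union of events determined by bounded space-time sets. By Fatou's lemma, upper bounds on the probabilities of such events pass to the limit. So Lemma 4, (2.2) and (2.4) hold on $\mathcal X$, and $\eta_t\in\mathcal X$ almost surely.

By (2.4), the limit does not depend on the exhaustion, so $P_t$ commutes with translations. Moreover, for local $F$, the function $P_tF$ is uniformly approximated by its values on truncations, on sets where $Y^\theta(0)$ is bounded for a small enough $\theta$. Together with (2.2), this transfers the Markov property to the limit.

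## 3. The kinetic equation

Equation (1.1) is an ordinary differential equation in $L^\infty$ that preserves positivity. Let $\phi=e^{-\alpha|x|}$. The argument for (2.1) gives

$$\partial_t(\phi*u)\le C-\phi*u,\qquad\partial_tu\le C\,\phi*u-mu.\tag{3.1}$$

Hence nonnegative solutions are global, and $u_t\le C+C\|u_0\|_\infty e^{-mt}$.

**Lemma 5.** For every $M'$ there is $\delta>0$ with the following property. For every $\delta'>0$ there is $t_0$ such that, if $0\le u_0\le M'$ and $\int_{Q_0}u_0\ge\delta'$, then $u_t\ge2\delta$ on $B_{101}$ for all $t\ge t_0$.

*Proof.* Let $\psi$ be the probability density proportional to $e^{-\theta|x|}$. Choose $\theta\le\alpha$ so small that

$$\iint a^+(x-y)\sqrt{\psi(x)\psi(y)}\,dx\,dy\ge m+\rho/2.$$

Since $u$ is bounded, $u_{t+1}\ge e^{-C}(a^+)^{*n}*u_t/n!$ for every $n$. Also $(a^+)^{*n}\ge c^n$ on $B_{cn}$. Therefore, for each $j>0$,

$$\int\psi u_t\ge j\quad\Longrightarrow\quad u_{t+1}(x)\ge\exp\big(-C_j(1+|x|)^2\big).\tag{3.2}$$

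For $t\ge1$ put $g(t)=\int\psi\log u_t$. By symmetrization and the arithmetic–geometric mean inequality,

$$g'=\iint a^+(x-y)\psi(x)\frac{u(y)}{u(x)}\,dx\,dy-m-\int\psi\,(a^-*u)\ge\frac\rho2-C\int\psi u.$$

So $g'\ge-C$ always, and $g'\ge\rho/4$ whenever $\int\psi u\le j$, for a suitable constant $j>0$.

The function $g$ is bounded above, and $g(1)\ge-C_{\delta'}$. Hence $\int\psi u_{t_1}\ge j$ for some $t_1\le C'_{\delta'}$. Given $t\ge t_1+1$, let $s$ be the last time in $[t_1,t-1]$ with $\int\psi u_s\ge j$. Then $g(s+1)\ge-C$ by (3.2), and $g$ is nondecreasing on $[s,t-1]$. It follows that $g(t)\ge-C$, with $C$ independent of $\delta'$. Jensen's inequality gives $\int\psi u_t\ge e^{-C}$. Apply (3.2) once more. ∎

**Proof of Proposition 2.** Case (b) is the comparison regime of [18]. The Fourier condition and the entropy below are standard for the non-local Fisher–KPP equation [19, 20].

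Condition (S1) follows from $\hat J(0)=m$ and $\hat a^+(k)<1$ for $k\ne0$. In case (b), use $\hat J\le\int J=m$. In case (c), use that $\hat a^->0$ near $0$ and that $1-\hat a^+$ is bounded below away from $0$.

For (S2), Lemma 5 and (3.1) bound $u$ above and away from zero, uniformly in time and in the data. The function $w=u-\rho$ satisfies

$$\partial_tw=J*w-(m+a^-*u)w.\tag{3.3}$$

In case (b), $\|J\|_1=m$, so $\|w_t\|_\infty$ decays exponentially.

For the other cases, suppose that $u\le\bar M$ after a time uniform in the data, and that

$$\sigma(k):=\rho\bar M^{-2}(1-\hat a^+(k))+\hat a^-(k)>0\quad\text{for all }k.\tag{3.4}$$

Then $\inf\sigma>0$ by the Riemann–Lebesgue lemma. Let $\psi=e^{-\theta|x-x_0|}$, $f=\sqrt\psi\,w$ and $H=\int\psi\,(w-\rho\log(u/\rho))$. Then $H\asymp\|f\|_2^2$, and

$$H'=\iint a^+(x-y)\psi(x)\frac{w(x)}{u(x)}(w(y)-w(x))\,dx\,dy-\int\psi w\,(a^-*w).$$

Replacing $\psi(x)$ by $\sqrt{\psi(x)\psi(y)}$ costs $O(\theta)\|f\|_2^2$. After this replacement, the first term symmetrizes to

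$$-\frac\rho2\iint a^+(x-y)\sqrt{\psi(x)\psi(y)}\,\frac{(w(x)-w(y))^2}{u(x)u(y)}\,dx\,dy.$$

By Plancherel, $H'\le-(\inf\sigma-C\theta)\|f\|_2^2\le-cH$ for small $\theta$. This is uniform in $x_0$, so $\|J*w_t\|_\infty$ decays exponentially. Now (3.3) gives (S2).

In case (a), (3.4) holds for every $\bar M$. In case (c), it holds for small $\rho$ once we show that we may take $\bar M=C\rho$, with $C$ independent of $\rho$.

To do so, let $\psi$ be the probability density proportional to $\exp(-\sqrt{1+\rho\|x\|_2^2})$. Taylor's formula and evenness give $a^+*\psi\le(1+C\rho)\psi$. The cell argument gives $\partial_t(\psi*u)\le C\rho\,\psi*u-c(\psi*u)^2$. Hence $\psi*u_t\le C\rho$ for $t\ge1/\rho$.

Put $p_s=e^{-s}\sum_{n\ge1}s^n(a^+)^{*n}/n!$. For $\|\lambda\|_2=\sqrt\rho$, the kernel $e^{\lambda\cdot x}a^+(x)$ has mass between $1$ and $1+C\rho$. Its normalization is bounded, and its Fourier transform has modulus at most $1-c\min(1,|k|^2)$. By Fourier inversion, the $n$-th convolution power of this normalization is at most $Cn^{-d/2}$. Summing over $n$ and taking $\lambda$ parallel to $x$ gives $p_{1/\rho}\le C\psi$.

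Dropping the competition term in (1.1), we obtain for $t\ge1/\rho$

$$\|u_{t+1/\rho}\|_\infty\le e^{1-1/\rho}\|u_t\|_\infty+C\rho.$$

Iteration proves the bound. ∎

## 4. Good sites and percolation

Divide each $Q_z$ into *cells* of side $h$, where $1/h\in\mathbb N$. For a signed measure $\xi$, let $\bar\xi$ be the function equal to $\xi(q)/(Kh^d)$ on each cell $q$.

Let $\omega(x)$ be the sum of the oscillations of $a^+$ and $a^-$ on the open ball of radius $3h$ about $x$. By dominated convergence, $\int\omega(x)e^{\alpha|x|}dx\to0$ as $h\to0$. For $x,x'$ in the same cell,

$$\big|K^{-1}a^\pm*\xi(x')-a^\pm*\bar\xi(x)\big|\le\omega*\overline{|\xi|}(x).\tag{4.1}$$

**Lemma 6.** There are $M,T_*\ge1$ with the following property. Let $T_0\ge T_*$ and $\varepsilon>0$. Take $L$ and $1/h$ large enough, and then $K$ large. For every finite initial configuration $\gamma$ there are events $\mathcal N_z$, $z\in\mathbb Z^d$, with

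$$\mathbb P\Big(\bigcap_{z\in S}\mathcal N_z\Big)\le e^{-cK|S|}\quad\text{for all finite }S,\tag{4.2}$$

such that, if $\bar\gamma\le2Me^{|\cdot-z|/L}$ and $\mathcal N_z$ fails, then:

* (i) $\bar\eta_t\le C_{T_0}e^{|\cdot-z|/L}$ for $t\le2T_0$, and $\bar\eta_{T_0}\le Me^{|\cdot-z|/L}$;
* (ii) $|\bar\eta_t-u_t|\le\varepsilon/2$ on $Q_z$ for $t\le2T_0$, for every solution of (1.1) with $0\le u_0\le6M$ and $u_0=\bar\gamma$ on $B_L(z)$.

*Proof.* **The noise.** Let $\mathcal M_q$ be the martingale part of $\eta_t(q)$, and $\mathcal A_q$ the integrated total jump rate of $\eta_t(q)$. Fix a small $\lambda\in(0,1/2]$ and put

$$\Xi_q=\sup_{t\le2T_0}\big(|\mathcal M_q(t)|-\lambda\mathcal A_q(t)\big).$$

The processes $\exp(\pm\lambda\mathcal M_q-\lambda^2\mathcal A_q)$ are supermartingales. Different cells have no common jumps. So a product over distinct cells, with each factor stopped at its own time, is again a supermartingale. Hence, for any finite family of cells and $r_q\ge0$,

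$$\mathbb P(\Xi_q>r_q\text{ for all }q)\le\prod_q2e^{-\lambda r_q}.$$

Write $e^{c\Xi}=1+\int_0^\infty ce^{cr}1_{\{\Xi>r\}}dr$ and expand the product. This gives $\mathbb E\exp\sum_qc_q\Xi_q\le\exp(4\lambda^{-1}\sum_qc_q)$ for $0\le c_q\le\lambda/2$. With $x_q$ the centre of $q$, define

$$\mathcal N_z=\Big\{\sum_qe^{-|x_q-z|/L}\,\Xi_q>\lambda Kh^d\Big\}.$$

Take $c_q=c'\sum_{z\in S}e^{-|x_q-z|/L}$ with $c'$ small. Markov's inequality yields (4.2) for large $K$.

**Proof of (i).** Let $z=0$, $g=e^{|x|/L}$ with $2/L\le\alpha$, and $v=\bar\eta$. Constants in the rest of this proof are independent of $h,L,\lambda$. Let $b,k$ be the birth and death rates of the cells, divided by $Kh^d$. Off $\mathcal N_0$,

$$v_t=v_0+\int_0^t(b-k)\,ds+n_t,\qquad|n_t|\le\lambda\int_0^t(b+k)\,ds+2\lambda g.$$

Thus $v_t+\frac12\int_0^tk\le v_0+g+\frac32\int_0^tb$. Since $b\le C\phi*v$ and $\phi*g\le Cg$, Gronwall's inequality gives

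$$v_t\le C_{T_0}g,\qquad|n_t|\le C_{T_0}\lambda g\qquad(t\le2T_0).$$

By (2.1), $\phi*(b-k)\le C-\phi*v$. Also $b-k\le C\phi*v-mv$. So $v-n$ satisfies (3.1) up to errors $C_{T_0}\lambda g$. Integrating,

$$v_t\le M_0+(CMe^{-mt}+C_{T_0}\lambda)g,$$

where $M_0\ge1$ and $C$ depend only on $d,m,a^\pm$. Take $M=2M_0$, then $T_*$ large, then $\lambda$ small in terms of $T_0$.

**Proof of (ii).** Put $r=v-u$. By (4.1),

$$\partial_t(r-n)=a^+*r-u\,(a^-*r)-(m+a^-*v)r+O\big((1+v)(\omega*v+K^{-1})\big).$$

The coefficient $m+a^-*v$ is nonnegative and at most $C_{T_0}g$. Therefore

$$\partial_t|r-n|\le C(a^++a^-)*|r-n|+o(1)\,e^{\alpha|x|},$$

where $o(1)\to0$ as $h,\lambda,1/K\to0$. Initially $\sup_x|r_0|e^{-\alpha|x|}\le8Me^{-\alpha L/2}$. Gronwall's inequality in this weighted norm proves (ii). ∎

### Choice of constants

Fix $M$ from Lemma 6, and $\delta\le\rho/2$ from Lemma 5 with $M'=6M$. Fix $\varepsilon\le\delta$. Under (S), Section 5 requires $\varepsilon$ to be small in terms of $d,m,a^\pm$ only.

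Choose $T_0\ge T_*$ so that Lemma 5 applies at time $T_0$ with $\delta'=\delta$. Under (S), we also require

$$0\le u_0\le6M,\quad\inf_z\int_{Q_z}u_0\ge\delta\quad\Longrightarrow\quad\|u_t-\rho\|_\infty\le\varepsilon/2\ \text{ for }t\ge T_0.\tag{4.3}$$

This is possible by Lemma 5 and (S2). Finally, fix $L\ge200$ and $h$ as in Lemma 6, with $\|\omega\|_1\le\varepsilon$ and $a^+\ge a_0$ on $B_{2h}$. From now on $K$ is large.

Call a site $z$ **good** for $\gamma$ if

$$\gamma(Q_z)\ge\delta K\quad\text{and}\quad\bar\gamma\le Me^{|\cdot-z|/L}\text{ everywhere}.$$

Otherwise it is *bad*. Let $A(\gamma)$ be the set of good sites. Badness is locally witnessed, and goodness is inherited by large truncations.

Fix a $\mathbb Z^d$-periodic configuration $\gamma^*$ with $\lfloor\rho Kh^d\rfloor$ points in each cell. All its sites are good. For $S\subset\mathbb Z^d$, let $\pi_S\gamma$ equal $\gamma^*$ on $\bigcup_{z\in S}Q_z$ and $\gamma$ elsewhere. Then

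$$A(\pi_S\gamma)\supset A(\gamma).\tag{4.4}$$

Suppose $z$ is within distance $100$ of a good site. Apply Lemmas 5 and 6 with $u_0=\bar\gamma1_{B_L(z)}$. They show that $z$ is good at time $T_0$ unless $\mathcal N_z$ occurs. So, with $p=e^{-cK}$, for every $\gamma\in\mathcal X$ and finite $S$,

$$\mathbb P_\gamma\big(S\cap A(\eta_{T_0})=\emptyset\big)\le p^{\#\{z\in S:\ \mathrm{dist}(z,A(\gamma))\le100\}}.\tag{4.5}$$

### A dual percolation

Declare the points of $\mathbb Z^d\times\mathbb N_0$ closed independently with probability $p$. Put $\zeta^S_0=S$ and

$$\zeta^S_{n+1}=\{x\pm e_1:\ x\in\zeta^S_n,\ (x,n)\text{ not closed}\}.$$

For every site $y$ with $|y|\le99n$,

$$\mathbb P_\gamma\big(S\cap A(\eta_{nT_0})=\emptyset\big)\le\mathbb P\big((y+\zeta^S_n)\cap A(\gamma)=\emptyset\big).\tag{4.6}$$

For $n=1$ this follows from (4.5). The general case follows by induction and the Markov property.

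**Lemma 7.** Let $\tau$ be the extinction time of $\zeta^0$. For small $p$, all $n\ge1$ and all finite $S$ on a line parallel to $e_1$,

$$\mathbb P(\tau=n)\le p^{n/3},\qquad\mathbb P(0<|\zeta^0_n|\le n/6)\le p^{n/6},\qquad\mathbb P(\zeta^S\text{ dies out})\le p^{|S|/7}.$$

*Proof.* The first bound is the contour argument of [21]. Centre a diamond $\{|x|+|t|\le1\}$ at each point of the planar cluster. If $\tau=n$, the outer boundary of their union passes through $(0,-1)$ and has length $k\ge2n+2$. There are at most $3^k$ such contours. Half of the edges face upwards, and each of these belongs to a closed point. So the contour determines at least $k/4$ closed points. Now sum $(3p^{1/4})^k$ over $k$.

The second bound follows from $\mathbb P(\tau=n+1)\ge p^{n/6}\,\mathbb P(0<|\zeta^0_n|\le n/6)$.

For the third, explore the cluster of the leftmost point $x_1$ of $S$. If it dies at time $n_1$, continue from the first point of $S$ at distance at least $2n_1$ to the right of $x_1$. Its forward cone avoids everything explored so far. If all clusters die, we obtain times $n_1,\dots,n_j$ with sum $N\ge|S|/2$. Each such sequence has probability at most $p^{N/3}$, and there are $2^{N-1}$ sequences with sum $N$. ∎

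Define

$$V_z(\gamma)=\sum_{n\ge0}K^{n+1}\,\mathbb P\big(\zeta^z_n\ne\emptyset,\ \zeta^z_n\cap A(\gamma)=\emptyset\big)\in[0,\infty].$$

Then $V_z(\gamma^*)=0$, $V_z\circ\pi_S\le V_z$, and $V_z\ge K$ if $z$ is bad. Applying (4.6) for one step to each $\zeta^z_n$ gives

$$P_{T_0}V_z\le K^{-1}V_z+\sum_{n\ge1}K^n\,\mathbb P(\tau=n)\le K^{-1}V_z+e^{-cK}.\tag{4.7}$$

## 5. A local change is forgotten

Assume (S) in Sections 5 and 6. Put $\ell=\lceil\log^2K\rceil$. Let $T$ be a multiple of $T_0$ with $T=C_*\log K+O(1)$, where $C_*$ is a large constant.

**Proposition 8.** Suppose $\gamma,\gamma'\in\mathcal X$ differ only in $Q_z$, and all sites of $B_{4\ell}(z)$ are good for both. Then

$$\|P_T(\gamma,\cdot)-P_T(\gamma',\cdot)\|\le K^{-1/6}.$$

*Proof.* Take $z=0$. The distance is a supremum over local events, so we may assume that $\gamma,\gamma'$ are finite.

**Step 0: the density becomes flat.** Call a configuration $\eta$ *flat* if $|\bar\eta-\rho|\le\varepsilon$ on $B_{3\ell}$ and $\bar\eta(x)\le Ke^{\alpha\,\mathrm{dist}(x,B_{3\ell})/2}$ everywhere. For flat $\eta$ and large $K$, (4.1) gives

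$$|K^{-1}a^\pm*\eta-\rho|\le C\varepsilon\le\rho/2\quad\text{on }B_{2\ell},\tag{5.1}$$

where $C$ depends only on $d,m,a^\pm$.

Apply Lemma 6 at the times $nT_0\le T$ and at all sites of $B_{4\ell}$. Take $u_0=\bar\eta_{nT_0}$ on the corresponding cubes and $u_0=\rho$ elsewhere. Except with probability $CT\ell^de^{-cK}$, these sites stay good, and (4.3) shows that $\eta_t$ is flat for all $t\in[T_0,T]$. The same holds for $\eta'_t$.

Let $\sigma$ be the first time $t\ge T_0$ at which one of the processes is not flat, or they differ outside $B_\ell$. Together with Lemma 4, this gives

$$\mathbb P(\sigma\le T)\le K^{-1}.\tag{5.2}$$

**Step 1: few discrepancies remain.** Put

$$\xi=\eta-\eta',\qquad X=K\bar\xi,\qquad D=K\overline{|\xi|},\qquad N=|\eta\triangle\eta'|=\|D\|_1.$$

Let $\tilde\kappa=m+K^{-1}(a^-*\eta-a^-(0))$. The drift of the signed measure $\xi$ is exactly

$$(a^+*\xi)\,dx-\tilde\kappa\,\xi-K^{-1}(a^-*\xi)\,\eta'.$$

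Since the processes share their marks, discrepancies are created at the absolute difference of the rates. So the drift of $|\xi|$ is at most

$$|a^+*\xi|\,dx+K^{-1}|a^-*\xi|\,\eta'-m|\xi|.$$

For $T_0\le t<\sigma$, both $X$ and $D$ are supported on the cells meeting $B_\ell$. On these cells, (4.1) and (5.1) show that the drifts $\dot X,\dot D$ satisfy

$$\big|\dot X-(J*X-X)\big|\le C\varepsilon(D+a^-*D)+C\,\omega*D,$$

$$\dot D\le C(a^++a^-)*|X|+C\,\omega*D-mD.$$

The measure $\xi$ jumps at total rate at most $CN$. Each jump of $X$ or $D$ has squared $L^2$ norm $h^{-d}$.

By (S1) and the Riemann–Lebesgue lemma, $g:=1-\sup\hat J>0$. Put $\Phi=\|X\|_2^2+\vartheta\|D\|_2^2$ with $0<\vartheta\le1$. By Plancherel and Young's inequality, the drift of $\Phi$ is at most

$$-2g\|X\|_2^2+C\vartheta\|X\|_2\|D\|_2-(2m\vartheta-C\varepsilon)\|D\|_2^2+Ch^{-d}N.$$

Here $C$ depends only on $d,m,a^\pm$. Choose $\vartheta$ small, and then $\varepsilon$ small, so that the first three terms sum to at most $-c\Phi$. This and (5.1) are the only conditions on $\varepsilon$ imposed in this section.

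Since $N\le C\ell^{d/2}\|D\|_2$, the drift is at most $-c\Phi/2+C\ell^d$. On $\{\sigma>T_0\}$ we have $\Phi_{T_0}\le CK^2\ell^d$. Also $N\le\|D\|_2^2$, because cell counts are integers. For $C_*$ large, we conclude that

$$\mathbb E[N_{T/2};\ \sigma>T/2]\le C\ell^d.\tag{5.3}$$

**Step 2: the remaining discrepancies are invisible.** Condition on the pair at time $T/2$, on the event that $\sigma>T/2$ and $N=N_{T/2}\le K^{1/5}$. Put $G=\eta'_{T/2}\setminus\eta_{T/2}$ and $G'=\eta_{T/2}\setminus\eta'_{T/2}$.

We define two laws for a process $(\chi_t)_{t\le T/2}$ started from $\eta_{T/2}\cup\eta'_{T/2}$. Under $\mathbb Q$, births have intensity $b=a^+*(\chi\setminus G)$, and each $x\in\chi$ dies at rate $k_x=\kappa(x,\chi\setminus G)$. Thus particles of $G$ suffer competition but have no effect on the others. Define $\mathbb Q'$, $b'$ and $k'_x$ in the same way with $G'$.

Under $\mathbb Q$, $\chi\setminus G$ is our process started from $\eta_{T/2}$. Under $\mathbb Q'$, $\chi\setminus G'$ is our process started from $\eta'_{T/2}$. With $E=G\cup G'\subset B_\ell$, we have

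$$|b-b'|\le a^+*E,\qquad|k_x-k'_x|\le K^{-1}a^-*E(x).$$

While $\chi\setminus G$ is flat, (5.1) therefore gives

$$\begin{aligned}\mathfrak h&:=\int(\sqrt b-\sqrt{b'})^2+\sum_{x\in\chi}\big(\sqrt{k_x}-\sqrt{k'_x}\big)^2\\&\le\frac CK\int(a^+*E)^2+\int_{B_{2\ell}^c}a^+*E+\frac{CN}{K^2}\sum_{y\in E}a^-*\chi(y)\le\frac{CN^2}K.\end{aligned}$$

Stop both laws when $\chi\setminus G$ ceases to be flat. We use the standard Hellinger estimate [22]. The geometric mean of the two stopped path densities equals $\exp(-\frac12\int\mathfrak h\,dt)$ times the path density of the nonexplosive process with rates $\sqrt{bb'}$ and $\sqrt{k_xk'_x}$. Its integral is thus at least $\exp(-CTN^2/K)$. By Cauchy–Schwarz, the stopped laws are at distance at most $(CTN^2/K)^{1/2}\le K^{-1/4}$.

Under either law, some particle of $E$ survives for time $T/2$ with probability at most $Ne^{-mT/2}\le K^{-1}$. The $\mathbb Q$-probability of stopping, averaged over the conditioning, is at most $\mathbb P(\sigma\le T)$. By (5.2), (5.3) and Markov's inequality, the required distance is at most

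$$CK^{-1}+C\ell^dK^{-1/5}+K^{-1/4}\le K^{-1/6}.\qquad∎$$

## 6. Contraction

Fix a small $\beta\le\min\{\alpha,1/(2L)\}$ and define

$$U_z=1+Y^\beta_\gamma(z),\qquad\mathcal V_z=1+\sum_ye^{-|y-z|/\ell}V_y,\qquad W_z=(U_z\mathcal V_z)^{1/4}.$$

Then $W_z\circ\pi_S\le CW_z$ for every $S$, and $\mathcal V_y\le e^{|y-z|/\ell}\mathcal V_z$. By (2.2), (4.7) and Cauchy–Schwarz, for $n\ge1$,

$$P_{nT_0}\mathcal V_z\le2+K^{-1}\mathcal V_z,\qquad\big(P_{nT_0}W_y^2\big)^{1/2}\le Ce^{|y-z|/(4\ell)}(2+K^{-1}\mathcal V_z)^{1/4}.\tag{6.1}$$

Suppose $\gamma,\gamma'$ differ only in $Q_z$. In Lemma 4 we have $y\le U_z(\gamma\cup\gamma')e^{\beta R}$. For $\beta$ small, the bound there is at most $K^CU_z(\gamma\cup\gamma')^Ce^{-cR}$. A probability is at most its $(1/\log K)$-th power, so

$$\mathbb P\big(\text{the processes differ outside }B_R(z)\text{ by time }T\big)\le C\,U_z(\gamma\cup\gamma')\,e^{-8R/\ell}.\tag{6.2}$$

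For bounded measurable $F$, put

$$\mathrm{osc}_zF=\sup_{\gamma:\,W_z(\gamma)<\infty}\frac{|F(\gamma)-F(\pi_z\gamma)|}{W_z(\gamma)},\qquad[F]=\sum_ze^{|z|/(2\ell)}\,\mathrm{osc}_zF.$$

**Proposition 9.** We have $[P_TF]\le K^{-1/25}[F]$.

*Proof.* Fix $z$ and $\gamma$ with $W_z(\gamma)<\infty$. Let $\mu,\mu'$ be the laws at time $T$ from $\gamma$ and $\pi_z\gamma$. Let $\Delta_y$ be the total variation distance between their restrictions to the cubes $Q_{y'}$ with $|y'-z|\ge|y-z|$. Then $\Delta_y\le\Delta_z=\|\mu-\mu'\|$. By (6.2), also $\Delta_y\le CU_z(\gamma)e^{-8|y-z|/\ell}$.

Enumerate the sites as $y_1,y_2,\dots$ by increasing distance from $z$. Put $F_0=F$, $F_k=F\circ\pi_{\{y_1,\dots,y_k\}}$ and $G_k=F_{k-1}-F_k$. The function $G_k$ depends only on the cubes $Q_{y_j}$ with $j\ge k$, and $|G_k|\le CW_{y_k}\mathrm{osc}_{y_k}F$. A maximal coupling of the restricted laws and Cauchy–Schwarz give

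$$|\mu(G_k)-\mu'(G_k)|\le\Delta_{y_k}^{1/2}\big(\|G_k\|_{L^2(\mu)}+\|G_k\|_{L^2(\mu')}\big).$$

The remainder $|\mu(F_k)-\mu'(F_k)|$ is at most $2\|F\|_\infty\Delta_{y_{k+1}}$, which tends to $0$. Sum over $k$, using (6.1) and $\Delta_y^{1/2}\le\Delta_z^{1/4}\Delta_y^{1/4}$:

$$|\mu(F)-\mu'(F)|\le C\Big(\Delta_z\,U_z(\gamma)\big(2+K^{-1}\mathcal V_z(\gamma)\big)\Big)^{1/4}\sum_ye^{-|y-z|/\ell}\,\mathrm{osc}_yF.$$

If all sites of $B_{4\ell}(z)$ are good for $\gamma$, then $\Delta_z\le K^{-1/6}$ by (4.4) and Proposition 8. Otherwise $\mathcal V_z(\gamma)\ge e^{-4}K$. In both cases $\Delta_z(2+K^{-1}\mathcal V_z)\le CK^{-1/6}\mathcal V_z$. Hence

$$\mathrm{osc}_z(P_TF)\le CK^{-1/24}\sum_ye^{-|y-z|/\ell}\,\mathrm{osc}_yF.$$

Summing over $z$ gives $[P_TF]\le C\ell^dK^{-1/24}[F]$. ∎

Let $F$ be local. By (6.2), $\mathrm{osc}_z(P_tF)\le C_Fe^{-2|z|/\ell}$ for $t\le T$. Since $T=O(\log K)$, Proposition 9 gives

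$$[P_tF]\le C_{F,K}\,e^{-ct}\qquad(t\ge0),\tag{6.3}$$

with $c$ independent of $K$. Put $f(t)=P_tF(\gamma^*)$. Replace the cubes of $\gamma$ by those of $\gamma^*$ one at a time, and use (2.4) to pass to the limit. This gives

$$|P_tF(\gamma)-f(t)|\le C\sum_yW_y(\gamma)\,\mathrm{osc}_y(P_tF)\tag{6.4}$$

whenever the weights are finite. Integrating against $P_{nT_0}(\gamma^*,\cdot)$ and using (6.1), we obtain

$$\sup_{n\ge0}|f(t+nT_0)-f(t)|\le C_{F,K}\,e^{-ct}.\tag{6.5}$$

## 7. Survival and existence of an equilibrium

This section does not use (S). Let $I_r(y)=\{y+je_1:j\in\mathbb Z,\ |j|\le r\}$. Call this segment *full* if at most $r/50$ of its sites are bad.

**Lemma 10.** Suppose $r$ is a positive multiple of $8$ and $I_r(y_0)$ is full for $\gamma$. Put $k_n=\lceil\log^2n\rceil$. With probability at least $1-e^{-r}-o(1)$ as $n\to\infty$, all segments $I_{k_n}(y)$ with $|y|\le3n$ are full at time $nT_0$. In particular, the process survives with probability at least $1-e^{-r}$.

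*Proof.* First let $r/8\le n\le r/2$ and $S\subset I_{r/2}(y)$, where $|y-y_0|\le12r$. Apply (4.6) with the shift $y_0-y$. The shifted set $\zeta_n^S$ lies in $I_r(y_0)$. If it misses $A(\gamma)$, it has at most $r/50\le n/6$ points. By Lemma 7,

$$\mathbb P(\text{all sites of }S\text{ are bad at time }nT_0)\le p^{|S|/7}+|S|p^{n/6}\le e^{-cK|S|}.$$

A segment $I_{2r}(y)$ with $|y-y_0|\le10r$ is covered by four such segments. So the same bound, with a smaller $c$, holds for its subsets. A union bound over subsets gives, for $1\le k\le2r$ and $|y-y_0|\le10r$,

$$\mathbb P(I_k(y)\text{ is not full at time }nT_0)\le2^{2k+1}e^{-cKk/50}\le e^{-k}.\tag{7.1}$$

Now put $r_i=2^ir$. Every large $n$ can be written as $n_0+\dots+n_j$ with integers $n_i\in[r_i/8,r_i/2]$, because the ranges for consecutive $j$ overlap. Then $n\le r_j$. At step $i<j$, use (7.1) to make $I_{r_{i+1}}(y_0)$ full. At the last step, use it with $k=k_n$ for all $|y|\le3n$. The total failure probability is at most $\sum_{i\ge1}e^{-r_i}+Cn^de^{-k_n}$. ∎

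Call a site $z$ *$R$-tame* for $\gamma$ if $\gamma\cap B_R(z)\ne\emptyset$ and $U_z(\gamma)=1+Y^\beta_\gamma(z)\le R$.

**Lemma 11.** Fix $K,r,R$ and $\epsilon>0$. There are a box $\Lambda$ and $p_*>0$ with the following property. If $z$ is $R$-tame for $\gamma$, there is an event $\mathcal E$, determined by the marks in $z+\Lambda$, such that $\mathbb P(\mathcal E)\ge p_*$ and

$$\mathbb P\big(\text{all sites of }I_r(z)\text{ are good throughout }[T_0,2T_0]\ \big|\ \mathcal E\big)\ge1-\epsilon.$$

*Proof.* Take $z=0$. Fix a level $R'$ and a box $\Lambda\supset B_{R+r+1}$ made of unit cubes. While $U_0\le R'$, all birth intensities and death rates in $\Lambda$ are at most some $H\ge\max\{a_0,m\}$.

Let $\mathcal E$ be the event that, up to time $2T_0$, the marks in $\Lambda$ of height at most $H$ behave as follows.

* Each cell $q$ contains exactly $\gamma^*(q)$ birth marks. They occur before $T_0/2$ and have height at most $a_0$. Each lies within $2h$ of an earlier one or of an initial particle in $\Lambda$.
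* The particles so created have no death marks.
* Each initial particle has exactly one death mark. It occurs in $(T_0/2,T_0)$ and has height at most $m$.

The number of initial particles in $\Lambda$ is at least one and is bounded in terms of $K,R,\Lambda$. Hence $\mathbb P(\mathcal E)\ge p_*>0$.

First let $\gamma$ be finite. Condition on $\mathcal E$ and stop when $U_0$ exceeds $R'$. Births inside $\Lambda$ add at most $C$ to $U_0$. Births outside increase it at mean rate at most $CU_0$. So stopping occurs by time $2T_0$ with probability at most $(R+C)e^{2CT_0}/R'$. Choose $R'$, independently of $\Lambda$, to make this at most $\epsilon$.

If there is no stopping, then during $[T_0,2T_0]$ we have $\bar\eta_t=\overline{\gamma^*}$ in $\Lambda$. Outside $\Lambda$,

$$\bar\eta_t(x)\le CR'h^{-d}e^{\beta|x|}\le Me^{(|x|-r)/L},$$

provided $\Lambda$ is large. So all sites of $I_r(0)$ are good. The event $\mathcal E$ is the same for all large truncations, so the bound extends to infinite $\gamma$. ∎

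**Proof of Theorem 1.** For nonempty $\gamma$, the origin is $R$-tame for some $R$. Lemmas 11 and 10 give survival with positive probability.

For existence, start from $\gamma^*$ shifted by a uniform vector in $Q_0$, and take Cesàro averages of the laws at the times $nT_0$. By (2.2), they are tight in the vague topology on counting measures. Let $\nu_0$ be a limit point. It is translation invariant and has finite intensity. By (4.6) and Lemma 7, it gives probability at least $1/2$ to the closed event $\{\gamma(B_2)\ge1\}$.

Let $\mathcal D$ be the null set consisting of $0$ and the discontinuities of $a^-$. Let $O\supset\mathcal D$ be open and symmetric. Let $Z$ count the pairs of particles in the interior of $B_R$ whose difference lies in $O$. Then

$$\mathcal LZ\le-2mZ+C_{K,R}\,|O|\,Y(0)^2.$$

By (2.2) and lower semicontinuity, $\nu_0(Z)\le C_{K,R}|O|$. Since $|O|$ can be arbitrarily small, $\nu_0$-almost every configuration is simple, lies in $\mathcal X$, and has no pair difference in $\mathcal D$.

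Let $F$ be local and vaguely continuous. At finite configurations with no pair difference in $\mathcal D$, $P_{T_0}F$ is continuous in the positions. Indeed, match the initial particles of two nearby configurations and use the same marks. The rate at which the coupling breaks tends to zero along almost every trajectory. This follows from the $L^1$ continuity of translations of $a^+$ and the continuity of $a^-$ off $\mathcal D$.

By (2.4) and (2.2), we may truncate to a large box with an error that is uniformly small under our laws and under $\nu_0$. Hence integrals of $P_{T_0}F$ pass to the limit, and $\nu_0P_{T_0}=\nu_0$.

The law $T_0^{-1}\int_0^{T_0}\nu_0P_s\,ds$ is stationary. It differs from $\delta_\emptyset$ because $\emptyset$ is absorbing. Remove its atom at $\emptyset$ and normalize. ∎

## 8. Proof of Theorem 3

Fix a local $F$ and recall that $f(t)=P_tF(\gamma^*)$.

**Convergence from a full segment.** We claim that, for $\gamma$ as in Lemma 10,

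$$\limsup_{t\to\infty}|P_tF(\gamma)-f(t)|\le2\|F\|_\infty e^{-r}.\tag{8.1}$$

Write $t=nT_0+s$ with $t^{1/4}\le s\le t^{1/4}+T_0$. Put $k=k_n$ and $\hat\gamma=\pi_{\{|z|>n\}}\eta_{nT_0}$.

On the event of Lemma 10, every unreplaced point lies within $k+1$ of a good site. So the cell densities of $\hat\gamma$ are at most $Me^{(k+1)/L}$, and all sites with $|y|\ge2n$ are good for $\hat\gamma$. By (4.4), every segment $I_k(y)$, $y\in\mathbb Z^d$, is then full for $\hat\gamma$.

For $j\ge k$, each $I_j(y)$ therefore has at most $j/25$ bad sites. By Lemma 7,

$$V_y(\hat\gamma)\le\sum_{j<k}K^{j+1}+\sum_{j\ge k}K^{j+1}p^{j/6}\le3K^k.$$

Hence $\sup_yW_y(\hat\gamma)\le C_K(eK)^k$. Since $k=o(s)$, (6.3)–(6.5) give $P_sF(\hat\gamma)-f(t)\to0$, uniformly on this event.

By (2.2) and Markov's inequality, with probability $1-O(1/n)$ we have $Y_{\eta_{nT_0}}(x)\le(n+|x|)^{d+1}$ at all sites. In that case (2.4) gives

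$$|P_sF(\hat\gamma)-P_sF(\eta_{nT_0})|\le C_{F,K}\sum_{|z|>n}|z|^Ce^{Cs-c|z|/s}\longrightarrow0.$$

This proves (8.1).

**Part 1.** Let $\sigma_r$ be the first multiple of $T_0$ at which some $I_r(y)$ consists of good sites. Define

$$\Theta(\gamma)=\lim_{r\to\infty}\mathbb P_\gamma(\sigma_r<\infty),$$

a decreasing limit. By Lemma 11,

$$\mathbb P(\sigma_r>t,\ 0\text{ is }R\text{-tame for }\eta_t)\le C_{K,r,R}\,\mathbb P(t<\sigma_r\le t+2T_0)\longrightarrow0.$$

By (2.2), $\mathbb P(U_0(\eta_t)>R)\le C/R$ for $t\ge1$. Hence $\mathbb P(\sigma_r>t,\ \eta_t\cap B\ne\emptyset)\to0$ for every bounded $B$.

On $\{\sigma_r<\infty\}$, apply the Markov property, (8.1) and (6.5). Letting $t\to\infty$ and then $r\to\infty$ gives

$$P_tF(\gamma)-(1-\Theta(\gamma))F(\emptyset)-\Theta(\gamma)f(t)\longrightarrow0.\tag{8.2}$$

Integrate (8.2) against the law $\nu$ of Theorem 1. The choice $F=1_{\{\gamma\cap B_R=\emptyset\}}$ gives $1-\nu(\Theta)\le\nu(\gamma\cap B_R=\emptyset)$ for every $R$. Thus $\nu(\Theta)=1$. For general $F$ we then obtain $f(t)\to\nu(F)$, and (8.2) is the asserted convergence. Integrating it against any stationary law gives the classification.

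**Part 2.** Fix a large $R$. Suppose a finite nonempty $\gamma$ has no $R$-tame site. With the counts $N_j$ from the proof of (2.1), Young's inequality gives

$$(R-1)|\gamma|\le\sum_z\gamma(Q_z)Y^\beta_\gamma(z)\le CK^{-1}\sum_jN_j^2.$$

So the total death rate is at least $2|\gamma|$, and $\mathcal L|\gamma|\le-1$. A one-point configuration has a tame site. Therefore every finite nonempty population almost surely reaches a configuration with a tame site.

By Lemma 11, $\mathbb P_\gamma(\sigma_r<\infty)$ is bounded below over finite nonempty $\gamma$. Lévy's zero–one law shows that $\sigma_r<\infty$ almost surely on survival. Conversely, Lemma 10 gives $\mathbb P(\sigma_r<\infty,\text{ extinction})\le e^{-r}$. So $\Theta$ is the survival probability.

In the two other cases, $\gamma$ has infinitely many $R$-tame sites for some $R$. For a translation-invariant law, this follows from Poincaré recurrence. Apply Lemma 11 at $j$ tame sites with disjoint boxes. The events $\mathcal E_1,\dots,\mathcal E_j$ are independent. Let $Z$ count those that occur, and $Z'$ those that occur without producing a good segment.

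Then $\mathbb EZ'\le\epsilon\,\mathbb EZ$, so $\mathbb P(Z'\ge\mathbb EZ/2)\le2\epsilon$. Also $\mathbb P(Z\le\mathbb EZ/2)\to0$ as $j\to\infty$. Thus $\mathbb P(\sigma_r<\infty)\ge1-2\epsilon$ for all $r$ and $\epsilon$, and $\Theta(\gamma)=1$.

**Part 3.** The law $\nu$ is the local limit of $P_{nT_0}(\gamma^*,\cdot)$. By Fatou's lemma, (2.2) and (6.1), we have $\nu(U_y)+\nu(\mathcal V_y)\le C$. Hence $\nu(W_y^2)\le C$, and (6.3)–(6.4) give the bound in $L^2(\nu)$.

For the covariance, put $r=\lfloor|z|/10\rfloor$. Stationarity gives

$$\mathrm{Cov}_\nu(F,G_z)=\sum_{j<r}\int\mathrm{Cov}_{P_T(\gamma,\cdot)}(P_{jT}F,P_{jT}G_z)\,\nu(d\gamma)+\mathrm{Cov}_\nu(P_{rT}F,P_{rT}G_z).$$

The last term is exponentially small in $r$. By (6.3), replacing $P_{jT}F$ by $(P_{jT}F)\circ\pi_{\{|y|\ge r\}}$ costs at most $C_{F,K}e^{-r/(2\ell)}$ in $L^1(\nu)$. The new function depends only on the configuration in $B_r$. Treat $G_z$ in the same way by translation.

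Now apply (6.2) cube by cube and integrate against $\nu$. Except with probability exponentially small in $r$, two things hold up to time $T$. The process agrees in $B_r$ with the one started from only the cubes $|y|\le2r$, and the latter stays inside $B_{3r}$.

Up to this error, $\eta_T\cap B_r$ is a function of $\gamma$ and the marks in $B_{3r}$. The same holds around $z$, and the two families of marks are independent given $\gamma$. So each term of the sum is exponentially small in $r$.

**Part 4.** Start from $\gamma^*$. By (4.6) and Lemma 7, all sites of $B_{4\ell}$ are good at time $nT_0$ with probability at least $1-C\ell^dp^{1/7}$. By Lemma 6 and (4.3), with probability $1-o(1)$ we then have $|\bar\eta_{(n+1)T_0}-\rho|\le\varepsilon$ on $Q_0$. This is uniform in $n$, so it holds under $\nu$.

By (2.2), $\gamma(Q_0)/K$ is bounded in $L^2(\nu)$, uniformly in $K$. Finally, $\varepsilon$ may be chosen arbitrarily small, and by uniqueness $\nu$ does not depend on this choice. Hence $\int\gamma(Q_0)\,\nu(d\gamma)=K(\rho+o(1))$. ∎
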